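\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem*{remark}{Remark}

\newcommand{\Av}{\mathop{\mathbb{E}}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Na\"\i ve corner averages over amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ and $T$ be commuting probability-preserving actions of a countable amenable group $G$. We prove that the averages of $(f_1\circ S^g)(f_2\circ T^g)$ converge in norm along every left F\o lner sequence. The same method gives convergence for squares and for three-term progressions. If $G$ is finitely generated, we also show that $A\cap (S^g)^{-1}A\cap (T^g)^{-1}A$ has positive measure for a syndetic set of $g$ whenever $A$ has positive measure.
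\end{abstract}

\section{Introduction}

Let $S$ and $T$ be commuting measure-preserving transformations of a probability space $(X,\mu)$, and write $fS$ for $f\circ S$. Conze and Lesigne~\cite{CL} proved that the averages
\[
\frac1N\sum_{n=1}^N f_1S^n\cdot f_2T^n
\]
converge in $L^2(\mu)$ for all bounded $f_1,f_2$. By the recurrence theorem of Furstenberg and Katznelson~\cite{FK}, if $f_1=f_2=1_A$ and $\mu(A)>0$, then the limit has positive integral over $A$. This is the ergodic form of the Ajtai--Szemer\'edi Theorem.

Now let $S$ and $T$ be commuting $\mu$-preserving actions of a countable amenable group $G$. Let $(F_n)$ be a \textbf{left F\o lner sequence}, meaning that $|hF_n\triangle F_n|/|F_n|\to0$ for each $h\in G$, and let $\Av$ denote the average over a finite set. There are two natural analogues of the averages above:
\begin{equation}\label{eq:naive}
\Av_{g\in F_n} f_1S^g\cdot f_2T^g
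\end{equation}
and
\begin{equation}\label{eq:BMZ}
\Av_{g\in F_n} f_1S^g\cdot f_2S^gT^g.
\end{equation}
They count the patterns that Austin~\cite{Aus} calls \textbf{na\"\i ve corners} and \textbf{BMZ corners} respectively. For Abelian $G$ the two are equivalent.

The averages~(\ref{eq:BMZ}) are well understood. Bergelson, McCutcheon and Zhang~\cite{BMZ} proved convergence and recurrence for them in 1997. For the longer products $\prod_i f_iT_1^g\cdots T_i^g$, Zorin-Kranich~\cite{ZK} proved convergence, and Austin~\cite{Aus2} gave another proof together with recurrence.

Those proofs do not cover~(\ref{eq:naive}). Van der Corput's inequality turns~(\ref{eq:BMZ}) into an average of the action $T$, but it turns~(\ref{eq:naive}) into an average of $S^gT^{g^{-1}}$, which is not an action. For nilpotent $G$ this map is still polynomial. In that case convergence follows from the work of Walsh~\cite{Wal} and Zorin-Kranich~\cite{ZK}, and there are recurrence theorems in~\cite{Lei,ZK2}. Beyond the virtually nilpotent case, convergence of~(\ref{eq:naive}) has to our knowledge remained open. Our main result settles it for all $G$.

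\begin{thmA}
Let $S$ and $T$ be commuting probability-preserving actions of a countable amenable group, and let $f_1,f_2\in L^\infty(\mu)$. Then the averages~(\ref{eq:naive}) converge in $L^2(\mu)$ along every left F\o lner sequence. The limit does not depend on the sequence.
\end{thmA}

Some hypothesis relating the two actions is needed. Convergence can fail for two $\mathbb{Z}$-actions that generate a solvable group~\cite{BL}.

Theorem A lets us insert an extra function into the convergence theorem of~\cite{ZK,Aus2}.

\begin{thmB}
Let $T_1,\dots,T_d$, with $d\geq2$, be commuting probability-preserving actions of a countable amenable group, and let $f_0,\dots,f_d\in L^\infty(\mu)$. Then
\[
\Av_{g\in F_n} f_0T_2^g\cdot\prod_{i=1}^d f_iT_1^g\cdots T_i^g
\]
converges in $L^2(\mu)$ along every left F\o lner sequence, to a limit that does not depend on the sequence.
\end{thmB}

When $d=2$ these averages count squares, and they include both~(\ref{eq:naive}) and~(\ref{eq:BMZ}). The method also applies to progressions under a single action. Call $(F_n)$ \textbf{two-sided} if $(F_n)$ and $(F_n^{-1})$ are both left F\o lner sequences. Every countable amenable group has such a sequence.

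\begin{thmC}
Let $T$ be a probability-preserving action of a countable amenable group, and let $f_0,f_1,f_2\in L^\infty(\mu)$. Along every two-sided F\o lner sequence, $\Av_{g\in F_n}f_1T^{g^{-1}}\cdot f_2T^g$ converges in $L^2(\mu)$. Consequently
\[
\lim_{n\to\infty}\Av_{g\in F_n}\int f_1\cdot f_0T^g\cdot f_2T^{g^2}\dd\mu
\]
exists. Neither limit depends on the sequence.
\end{thmC}

Theorems A, B and C are proved in Section~\ref{sec:conv}. For recurrence we need a mild assumption on $G$, which holds for every finitely generated group. A set $R\subseteq G$ is \textbf{syndetic} if $KR=G$ for some finite $K\subseteq G$.

\begin{thmD}
In the setting of Theorem A, suppose that $G$ has only finitely many subgroups of each finite index. If $\mu(A)>0$, then
\[
c:=\lim_{n\to\infty}\Av_{g\in F_n}\mu\big(A\cap (S^g)^{-1}A\cap (T^g)^{-1}A\big)>0,
\]
and the set of $g$ for which this intersection has measure greater than $c/2$ is syndetic.
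\end{thmD}

This is proved in Section~\ref{sec:rec}. The correspondence principle (see~\cite{BMZ}) turns it into a statement about sets. Let $G$ be finitely generated and amenable, and let $E\subseteq G\times G$ have positive upper Banach density with respect to left F\o lner sequences. Then for a syndetic set of $g$, the set of $(x,y)$ with
\[
\{(x,y),(gx,y),(x,gy)\}\subseteq E
\]
also has positive upper Banach density. This applies, for instance, to lamplighter groups and to the Grigorchuk group.

The starting point of this paper is Austin's treatment of na\"\i ve corners in compact quasirandom groups~\cite[Section 4]{Aus}. He observed that the average of $S^gT^{g^{-1}}$, although it is not an ergodic average, can be computed by Schur orthogonality, and that it is small on representations of large dimension. An infinite amenable group may have many small representations, so for us the remaining part is not negligible. We deal with it in two ways.

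For convergence, we apply the differencing argument a second time, which replaces $S^gT^{g^{-1}}$ by a commutator $S^{kgk^{-1}g^{-1}}$. Austin's dichotomy between small and large representations shows that the average of this commutator is central. That symmetry is enough to bring in the mean ergodic theorem. For recurrence, we pass to a finite-index subgroup on which the small representations that matter are Abelian.

The differencing argument is an infinitary form of Walsh's reduction~\cite{Wal}, which builds on Tao's~\cite{Tao}; compare also~\cite{Aus3}. Averaging over conjugates after two uses of the Cauchy--Schwarz inequality appears in the work on three-term progressions in finite groups~\cite{Tao2,Pel,BHR}. The last part of the recurrence proof is the compact-extension argument of~\cite{FK,BMZ}.

Our methods leave the following open.

\begin{question}
Do the averages $\Av_{g\in F_n}f_1T_1^g\cdot f_2T_2^g\cdot f_3T_3^g$ converge for three commuting actions of any countable amenable group?
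\end{question}

\begin{question}
Does Theorem D hold for all countable amenable groups? Is the second limit in Theorem C positive when $f_0=f_1=f_2=1_A$ and $\mu(A)>0$?
\end{question}

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is countable and amenable. By linearity we take all functions on probability spaces to be real-valued, but we complexify Hilbert spaces when using representation theory.

Since $(fT^g)T^h=fT^{gh}$, it is convenient to let all operators act on the right. Thus a unitary representation $\pi$ satisfies $(\xi\pi^g)\pi^h=\xi\pi^{gh}$. The mean ergodic theorem then says that, along any left F\o lner sequence, $\Av_{g\in F_n}\xi\pi^g$ converges in norm to the projection of $\xi$ onto the fixed vectors.

\subsection{Means and enlarged spaces}

A left F\o lner sequence $(F_n)$ and a non-principal ultrafilter $p$ on $\mathbb{N}$ define a \textbf{F\o lner mean}
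\[
m_g\,\varphi(g):=p\text{-}\lim_n\Av_{g\in F_n}\varphi(g)
\]
on bounded functions $\varphi$. It satisfies $m_g\varphi(hg)=m_g\varphi(g)$. If the sequence is two-sided, then it is also right-invariant. Means of vectors and operators are taken in the weak sense.

Let $(v_g)$ be a bounded family in a Hilbert space and let $\Phi\subseteq G$ be finite and non-empty. Then $m_gv_g=m_g\Av_{h\in\Phi}v_{hg}$, so convexity gives van der Corput's inequality in the form
\begin{equation}\label{eq:vdC}
\|m_gv_g\|^2\leq\Av_{h,h'\in\Phi}m_g\langle v_{hg},v_{h'g}\rangle.
\end{equation}

We shall also want to treat $g$ as an extra coordinate of the probability space. The bounded families $u=(u^g)_{g\in G}$ in $L^\infty(\mu)$ form a commutative C$^*$-algebra after complexification, and $u\mapsto m_g\int u^g\dd\mu$ is a state on it. By Gelfand duality, these families are the continuous functions on a compact probability space $X_m$, and
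\[
\|u\|^2_{L^2(X_m)}=m_g\|u^g\|_{L^2(\mu)}^2.
\]
Suppose that for each $g$ we are given a $\mu$-preserving action $R_g$ of $G$ on $X$. The automorphisms $(u^g)_g\mapsto(u^gR_g^h)_g$, for $h\in G$, preserve the state. Hence they define a probability-preserving action of $G$ on $X_m$. In particular, commuting actions on $X$ give commuting actions on $X_m$.

\subsection{Estimates from representation theory}

The first lemma is the standard extension to amenable groups of the mixing estimates in~\cite[Subsection 3.2]{Aus}.

\begin{lemma}\label{lem:mix}
Let $\pi$ be a unitary representation of $G$, and let $1\leq D\leq\infty$. Suppose that $\xi$ is orthogonal to every invariant subspace of dimension less than $D$. Then for any vector $\eta$ and any left F\o lner sequence,
\begin{align*}
\lim_n\Av_{h\in F_n}|\langle\xi\pi^h,\eta\rangle|^2&\leq D^{-1}\|\xi\|^2\|\eta\|^2,\\
\lim_n\Av_{h,h'\in F_n}|\langle\xi\pi^h,\xi\pi^{h'}\rangle|^2&\leq D^{-1}\|\xi\|^4.
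\end{align*}
\end{lemma}

\begin{proof}
Apply the mean ergodic theorem in the space of Hilbert--Schmidt operators. The averages of the rank-one operators $\langle\,\cdot\,,\xi\pi^h\rangle\,\xi\pi^h$ converge to a positive operator $K$ that commutes with $\pi$ and has trace at most $\|\xi\|^2$. The two limits in the statement are $\langle\eta K,\eta\rangle$ and $\|K\|_{\rm HS}^2$.

Each eigenspace of $K$ with non-zero eigenvalue is a finite-dimensional invariant subspace of the closed span of the orbit of $\xi$. So it has dimension at least $D$. Therefore $\|K\|\leq D^{-1}\|\xi\|^2$, and both bounds follow.
\end{proof}

The next two propositions use direct integral decompositions over the centre of a von Neumann algebra on a separable Hilbert space; see~\cite[Chapters IV and V]{Tak}. The first is the key to convergence.

\begin{proposition}\label{prop:comm}
Let $\pi$ be a unitary representation of $G$, and let $m$ and $m'$ be F\o lner means. Then the operator
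\[
C:=m'_k\,m_g\,\pi^{kgk^{-1}g^{-1}}
\]
commutes with $\pi$.
\end{proposition}

\begin{proof}
By restricting to cyclic subspaces we may assume that the Hilbert space is separable. Let $(F_n)$ and $(F_n')$ be the sequences defining $m$ and $m'$, and put
\[
\tau(a):=m_g\pi^{gag^{-1}},\qquad\text{so that}\qquad C=m'_k\,\pi^k\tau(k^{-1}).
\]
By the left-invariance of $m$, each $\tau(a)$ commutes with $\pi$. It therefore lies in the centre of the von Neumann algebra generated by $\pi$.

Let $\pi=\int^\oplus\pi_z\dd z$ be the central decomposition. Then $\tau(a)$ acts on the fibre over $z$ as a scalar $\tau_z(a)$ with $|\tau_z(a)|\leq1$. Almost every $\pi_z$ is a factor representation, so there are two cases.

\emph{Case 1: $\pi_z$ has no non-zero finite-dimensional subrepresentation.} By Lemma~\ref{lem:mix} with $D=\infty$,
\[
\Big|\Av_{k\in F_n'}\tau_z(k^{-1})\langle\xi\pi_z^k,\eta\rangle\Big|\leq\Av_{k\in F'_n}|\langle\xi\pi_z^k,\eta\rangle|\longrightarrow0
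\]
for all $\xi,\eta$ in this fibre. Put $d_z:=\infty$.

\emph{Case 2: $\pi_z$ is a multiple of an irreducible representation $\rho_z$ of finite dimension $d_z$.} Let $\chi_z$ be its character. F\o lner averages of continuous functions of $\rho_z^g$ converge to their Haar integrals over the closure of the image of $\rho_z$. So Schur's Lemma gives
\[
\Av_{g\in F_n}\pi_z^{gag^{-1}}\longrightarrow\chi_z(a)/d_z.
\]
By dominated convergence, $\tau_z=\chi_z/d_z$ for almost every such $z$. The Schur orthogonality relations now give
\[
\Av_{k\in F_n'}\tau_z(k^{-1})\pi_z^k\longrightarrow d_z^{-2}.
\]

Applying dominated convergence once more, we find that $C$ acts on the fibre over $z$ as the scalar $d_z^{-2}$, interpreted as $0$ in Case 1. Hence $C$ is central.
\end{proof}

The second proposition is needed only for recurrence. It is a version for amenable groups of Austin's estimate for averages over the pairs $(g,g^{-1})$.

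\begin{proposition}\label{prop:anti}
Let $S$ and $T$ be commuting unitary representations of a countable amenable group $H$ on a separable Hilbert space. Let $m$ be the mean of a two-sided F\o lner sequence in $H$, and put
\[
W:=m_g\,S^gT^{g^{-1}}.
\]
Let $L$ be a normal subgroup of $H$ that acts trivially in every unitary representation of $H$ of dimension less than $D$. If $\xi$ is orthogonal to all vectors fixed by both $S^L$ and $T^L$, then
\[
\|\xi W\|\leq2D^{-1/4}\|\xi\|.
\]
\end{proposition}

\begin{proof}
The projections onto the $S^L$-fixed vectors and onto the $T^L$-fixed vectors commute. So $\xi$ is the sum of two orthogonal vectors, one orthogonal to the first of these spaces and one orthogonal to the second. Replacing $g$ by $g^{-1}$ exchanges the r\^oles of $S$ and $T$. It therefore suffices to prove that $\|\xi W\|\leq D^{-1/4}\|\xi\|$ when $\xi$ is orthogonal to the $S^L$-fixed vectors.

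Apply~(\ref{eq:vdC}) to $v_g:=\xi S^gT^{g^{-1}}$. Acting on both entries of the inner product by $S^{g^{-1}}T^{h'g}$ gives
\[
\langle v_{hg},v_{h'g}\rangle=\langle\xi S^hT^{g^{-1}h^{-1}h'g},\xi S^{h'}\rangle.
\]
Hence, with $\tau(a):=m_gT^{g^{-1}ag}$,
\[
\|\xi W\|^2\leq\Av_{h,h'\in\Phi}\langle\xi S^h\tau(h^{-1}h'),\xi S^{h'}\rangle.
\]

Since $m$ is right-invariant, $\tau(a)$ lies in the centre of the von Neumann algebra generated by $T$. This centre commutes with $S$. Decomposing $S$ over it, we obtain
\[
\|\xi W\|^2\leq\int\Av_{h,h'\in\Phi}|\langle\xi_zS_z^h,\xi_zS_z^{h'}\rangle|\dd z.
\]
By the mean ergodic theorem for $L$, almost every $\xi_z$ is orthogonal to the $S_z^L$-fixed vectors. It is then orthogonal to every $S_z$-invariant subspace of dimension less than $D$. Let $\Phi$ run along a left F\o lner sequence. Lemma~\ref{lem:mix} and dominated convergence give
\[
\|\xi W\|^2\leq D^{-1/2}\int\|\xi_z\|^2\dd z=D^{-1/2}\|\xi\|^2.\qedhere
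\]
\end{proof}

\section{Convergence}\label{sec:conv}

This section proves Theorems A, B and C. Say that a bounded family $(a_h)_{h\in G}$ in a Hilbert space is \textbf{convergent} if $\Av_{h\in F_n}a_h$ converges in norm along every left F\o lner sequence. Interleaving two sequences shows that the limit is then independent of the sequence. Define \textbf{two-sided convergent} in the same way, using two-sided sequences only.

\subsection{Removing one function}

The following lemma removes one factor from an average. The price is a second copy of the other factors and a larger probability space.

\begin{lemma}\label{lem:reduce}
Let $R$ be a probability-preserving action of $G$ on $(X,\mu)$, and let $(u_h)_{h\in G}$ be bounded in $L^\infty(\mu)$. Define
\[
a_h^g:=u_h\cdot u_{hg}R^{g^{-1}}.
\]
Suppose that, for every F\o lner mean $m$, the family $h\mapsto a_h:=(a_h^g)_g$ is convergent in $L^2(X_m)$. Then $h\mapsto u_h\cdot fR^h$ is convergent in $L^2(\mu)$ for every $f\in L^\infty(\mu)$.

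The same holds with `two-sided convergent' in both the hypothesis and the conclusion.
\end{lemma}

\begin{proof}
Both versions have the same proof, in which all F\o lner sequences are taken from the relevant class. We may assume that $|u_h|\leq1$.

Let $V$ be the space of those $f\in L^2(\mu)$ for which $\Av_{h\in F_n}u_h\cdot fR^h$ converges in $L^1(\mu)$ along every F\o lner sequence. It is closed in $L^2(\mu)$. For bounded $f$ these averages are uniformly bounded, so convergence in $L^1$ implies convergence in $L^2$. It therefore suffices to show that $V^\perp=0$.

Let $v\in V^\perp$, and fix a F\o lner sequence $(F_n)$ and a non-principal ultrafilter $p$, with mean $m$. Let $b_n$ be the sign of $\Av_{g\in F_n}u_g\cdot vR^g$. Then
\begin{equation}\label{eq:dual}
\Big\|\Av_{g\in F_n}u_g\cdot vR^g\Big\|_1=\langle v,\psi_n\rangle,\qquad\text{where}\quad\psi_n:=\Av_{g\in F_n}(b_nu_g)R^{g^{-1}}.
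\end{equation}
Let $\psi$ be the weak limit of $\psi_n$ along $p$.

For fixed $h$, substitute $hg$ for $g$ in the definition of $\psi_n$. The F\o lner property gives
\[
\Big\|\psi_nR^h-\Av_{g\in F_n}(b_nu_{hg})R^{g^{-1}}\Big\|_\infty\longrightarrow0.
\]
Hence $u_h\cdot\psi R^h$ is the weak limit along $p$ of $\Av_{g\in F_n}b_nR^{g^{-1}}\cdot a_h^g$. Since $|b_n|\leq1$, convexity and the weak lower semicontinuity of the norm give
\[
\Big\|\sum_hw(h)\,u_h\cdot\psi R^h\Big\|_2^2\leq m_g\Big\|\sum_hw(h)a_h^g\Big\|_2^2=\Big\|\sum_hw(h)a_h\Big\|^2_{L^2(X_m)}
\]
for every finitely supported $w:G\to\mathbb{R}$.

Take $w$ to be the difference of the uniform measures on two terms of an arbitrary F\o lner sequence. The hypothesis shows that the averages of $u_h\cdot\psi R^h$ along that sequence are Cauchy. Thus $\psi\in V$, and so $\langle v,\psi\rangle=0$.

It follows that the norm in~(\ref{eq:dual}) tends to $0$ along $p$. Since $p$ and $(F_n)$ were arbitrary, $v\in V$. Hence $v=0$.
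\end{proof}

\subsection{An action and its generic conjugate}

Theorems A and C will both be reduced to the following statement. It involves only one action, together with its conjugate by the new coordinate $g$.

\begin{proposition}\label{prop:twist}
Let $S$ be a probability-preserving action of $G$ on $(X,\mu)$, and let $m$ be a F\o lner mean. Let $f\in L^\infty(\mu)$, and let $(w^g)_g$ be a bounded family in $L^\infty(\mu)$. Then
\[
h\longmapsto\big(fS^h\cdot w^gS^{ghg^{-1}}\big)_g
\]
is convergent in $L^2(X_m)$.
\end{proposition}

\begin{proof}
The actions $h\mapsto S^{ghg^{-1}}$, for $g\in G$, define an action $R$ on $X_m$. Regard $u_h:=fS^h$ as a function on $X_m$ that does not depend on $g$. The family in the statement is then $u_h\cdot wR^h$.

Apply Lemma~\ref{lem:reduce} on the space $X_m$, writing $k$ for the new variable. It suffices to show that, for every F\o lner mean $m'$, the functions
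\[
a_h:=\big(fS^h\cdot fS^{h}S^{kgk^{-1}g^{-1}}\big)_{k,g}
\]
form a convergent family in $L^2((X_m)_{m'})$. The family $w$ has now disappeared.

Put $M_{h,h'}:=fS^h\cdot fS^{h'}$, and let $C$ be the operator of Proposition~\ref{prop:comm} for the representation $S$ on $L^2(\mu)$. Then
\[
\langle a_h,a_{h'}\rangle=m'_k\,m_g\int M_{h,h'}\cdot M_{h,h'}S^{kgk^{-1}g^{-1}}\dd\mu=\langle M_{h,h'}C,M_{h,h'}\rangle.
\]
We have $M_{ht,h't}=M_{h,h'}S^t$, and $C$ commutes with $S^t$. Therefore
\[
\langle a_{ht},a_{h't}\rangle=\langle a_h,a_{h'}\rangle\qquad\text{for all }h,h',t\in G.
\]
So the rule $a_h\pi^t:=a_{ht}$ extends to a unitary representation $\pi$ on the closed span of these vectors. Since $a_h=a_e\pi^h$, the mean ergodic theorem completes the proof.
\end{proof}

\begin{remark}
In Proposition~\ref{prop:twist} the norm includes an average over $g$. No claim is made for an individual $g$. That average is what makes the operator $C$ central.
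\end{remark}

\subsection{Completed proofs of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
Apply Lemma~\ref{lem:reduce} with $u_h:=f_1S^h$ and $R:=T$. This gives
\[
a_h^g=f_1S^h\cdot f_1S^{hg}T^{g^{-1}}.
\]
Composing the $g$-th member of every family with the $\mu$-preserving map $S^{g^{-1}}T^g$ does not change norms in $L^2(X_m)$. It turns $a_h^g$ into
\[
f_1S^{hg^{-1}}T^g\cdot f_1S^h=f_1S^h\cdot w^gS^{ghg^{-1}},\qquad\text{where}\quad w^g:=f_1S^{g^{-1}}T^g.
\]
This family is convergent by Proposition~\ref{prop:twist}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $R_0:=T_2$, and let $R_i^g:=T_1^g\cdots T_i^g$ for $1\leq i\leq d$. We show by induction on $j\leq d$ that $h\mapsto\prod_{i=0}^jf_iR_i^h$ is convergent, for all probability spaces, commuting actions and bounded functions. The case $j=1$ is Theorem A.

Let $j\geq2$. For each $i<j$ we can write $R_j^g=R_i^gU_i^g$, where $U_i$ is the product of those actions among $T_1,\dots,T_j$ that do not occur in $R_i$. This action commutes with $R_i$. Apply Lemma~\ref{lem:reduce} with $u_h:=\prod_{i<j}f_iR_i^h$ and $R:=R_j$. This gives
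\[
a_h^g=\prod_{i<j}\big(f_i\cdot f_iU_i^{g^{-1}}\big)R_i^h.
\]
The expressions in parentheses define bounded functions on $X_m$. So this family is convergent by the inductive hypothesis for that space.
\end{proof}

\begin{proof}[Proof of Theorem C]
Apply the two-sided version of Lemma~\ref{lem:reduce} with $u_h:=f_1T^{h^{-1}}$ and $R:=T$. This gives
\[
a_h^g=f_1T^{h^{-1}}\cdot f_1T^{g^{-1}h^{-1}g^{-1}}=f_1T^{h^{-1}}\cdot w^gT^{gh^{-1}g^{-1}},\qquad\text{where}\quad w^g:=f_1T^{g^{-2}}.
\]
As $h$ runs over a two-sided F\o lner sequence, $h^{-1}$ runs over a left F\o lner sequence. So Proposition~\ref{prop:twist} shows that this family is two-sided convergent, which proves the first assertion.

For the second, multiply by $f_0$, integrate, and compose the integrand with $T^g$.
\end{proof}

\section{Recurrence}\label{sec:rec}

This section proves Theorem D. We assume from now on that $G$ has finitely many subgroups of each finite index. After passing to the factor generated by $A$, we may assume that $(X,\mu)$ is a standard probability space.

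Let $\N$ be the family of finite-index normal subgroups of $G$, directed by reverse inclusion. For $H\in\N$, Theorem A allows us to define
\[
\Lambda_H(f_0,f_1,f_2):=\lim_n\Av_{g\in\Phi_n}\int f_0\cdot f_1S^g\cdot f_2T^g\dd\mu,
\]
where $(\Phi_n)$ is any left F\o lner sequence in $H$.

If $J$ is a set of representatives for the left cosets of $H$, and $e\in J$, then $(J\Phi_n)$ is a left F\o lner sequence in $G$. Hence
\begin{equation}\label{eq:index}
\Lambda_G(f,f,f)\geq[G:H]^{-1}\Lambda_H(f,f,f)\qquad\text{whenever }f\geq0.
\end{equation}
So we need only find one $H$ for which the right-hand side is positive when $f=1_A$.

\subsection{Passing to finite-index subgroups}

The assumption on $G$ is used only in the next lemma.

\begin{lemma}\label{lem:small}
For any $H\in\N$ and $D<\infty$ there is $H'\in\N$, with $H'\leq H$, such that $[H',H']$ acts trivially in every unitary representation of $H$ of dimension less than $D$.
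\end{lemma}

\begin{proof}
We use two classical facts about subgroups of $\mathrm{GL}_d(\mathbb{C})$. First, a subgroup that contains no non-Abelian free group is virtually solvable~\cite{Tits}. Second, a virtually solvable subgroup has a triangularizable subgroup whose index is bounded in terms of $d$ alone. The latter is a theorem of Mal'cev and Platonov; see~\cite[Chapters 3 and 10]{Weh}.

The image of $H$ in a unitary representation is amenable, and a triangularizable group of unitary matrices is Abelian. So there is $j(D)<\infty$ such that every unitary representation of $H$ of dimension less than $D$ has Abelian image on some subgroup of index at most $j(D)$. Let $H'$ be the intersection of all subgroups of $G$ of index at most $j(D)[G:H]$.
\end{proof}

For $H\in\N$ define two $\sigma$-algebras:
\begin{itemize}
\item $\Q_H$ consists of the sets invariant under $S^l$ and $T^l$ for all $l\in[H,H]$;
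\item $\K_H$ consists of the sets invariant under $S^hT^{h^{-1}}$ for all $h\in H$.
\end{itemize}
Both increase as $H$ decreases. Since $[H,H]$ is normal in $G$, the $\sigma$-algebra $\Q_H$ is preserved by $S$ and $T$.

A function $\xi$ is $\K_H$-measurable if and only if $\xi S^h=\xi T^h$ for all $h\in H$. In that case, for $h,k\in H$,
\[
\xi S^{hk}=\xi T^hS^k=\xi S^kT^h=\xi T^{kh}=\xi S^{kh}.
\]
It follows that $\K_H\subseteq\Q_H$, and that $\K_H$ is preserved by $S^H$ and $T^H$.

Let $R$ be either $S$ or $T$, let $\B$ be a $\sigma$-algebra preserved by $R^H$, and let $|f|\leq1$. Define
\[
[f;R,H,\B]:=\lim_n\Av_{h,h'\in\Phi_n}\big\|\sfE(fR^h\cdot fR^{h'}\,|\,\B)\big\|_2^2\ \in[0,1].
\]
Let $\mu\times_\B\mu$ be the relatively independent self-joining over $\B$. By the mean ergodic theorem, this limit exists and equals the squared norm of the projection of $f\otimes f$ onto the $(R\times R)^H$-invariant functions in $L^2(\mu\times_\B\mu)$.

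The first description shows that $[f;R,H,\B]$ is non-decreasing as $\B$ increases. The second shows that it is non-decreasing as $H$ decreases. Consequently
\[
e_H(f,R):=\sup_{H'\in\N}[f;R,H',\Q_{H'}]-[f;R,H,\Q_H]
\]
tends to $0$ along $\N$, for each fixed $f$.

\begin{proposition}\label{prop:control}
If $|f_0|,|f_1|,|f_2|\leq1$ and $H\in\N$, then
\begin{multline*}
|\Lambda_H(f_0,f_1,f_2)|^2\leq\min\big\{[f_1;S,H,\K_H],\,[f_2;T,H,\K_H]\big\}^{1/2}\\
+\min\big\{e_H(f_1,S),\,e_H(f_2,T)\big\}^{1/2}.
\end{multline*}
\end{proposition}

\begin{proof}
Let $m$ be the mean of a two-sided F\o lner sequence in $H$, and let $W$ be as in Proposition~\ref{prop:anti}. For $h,h'\in H$ put
\[
M_1:=f_1S^h\cdot f_1S^{h'}\qquad\text{and}\qquad M_2:=f_2T^h\cdot f_2T^{h'}.
\]
Applying~(\ref{eq:vdC}) to $v_g:=f_1S^g\cdot f_2T^g$ gives
\begin{equation}\label{eq:control}
|\Lambda_H(f_0,f_1,f_2)|^2\leq\Av_{h,h'\in\Phi_n}\langle M_1W,M_2\rangle.
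\end{equation}

Fix $D$, and take $H'$ from Lemma~\ref{lem:small}. Let $P$ and $P'$ be the conditional expectations onto $\Q_H$ and $\Q_{H'}$. They commute with $W$. Split $M_1$ according to the orthogonal decomposition
\[
1=P+(P'-P)+(1-P').
\]

On $L^2(\Q_H)$ the map $g\mapsto S^gT^{g^{-1}}$ is a representation of $H$, because $[H,H]$ acts trivially there. Its space of fixed vectors is $L^2(\K_H)$, so $M_1PW=\sfE(M_1\,|\,\K_H)$. The third piece is controlled by Proposition~\ref{prop:anti} with $L=[H',H']$. Therefore
\begin{multline*}
|\langle M_1W,M_2\rangle|\leq\|\sfE(M_1\,|\,\K_H)\|_2\,\|\sfE(M_2\,|\,\K_H)\|_2\\
+\|M_1(P'-P)\|_2\,\|M_2(P'-P)\|_2+2D^{-1/4}.
\end{multline*}
Every norm on the right is at most $1$. Moreover,
\begin{align*}
\lim_n\Av_{h,h'\in\Phi_n}\|M_1(P'-P)\|_2^2&=[f_1;S,H,\Q_{H'}]-[f_1;S,H,\Q_H]\\
&\leq[f_1;S,H',\Q_{H'}]-[f_1;S,H,\Q_H]\leq e_H(f_1,S),
\end{align*}
and similarly for $M_2$.

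Substitute into~(\ref{eq:control}), use the Cauchy--Schwarz inequality in $(h,h')$, and let $n\to\infty$. This proves the desired bound with an additional term $2D^{-1/4}$. Now let $D\to\infty$.
\end{proof}

\subsection{The structured part of a function}

Let $R$ again be $S$ or $T$. Call $\phi\in L^2(\mu)$ \textbf{$R$-structured} if for every $\eps>0$ there are $H\in\N$ and $\phi_1,\dots,\phi_r\in L^2(\mu)$ with the following property. For every $h\in H$ there is a $\K_H$-measurable partition $(B_{h,j})_{j\leq r}$ of $X$ such that
\begin{equation}\label{eq:struct}
\Big\|\phi R^h-\sum_{j\leq r}1_{B_{h,j}}\phi_j\Big\|_2\leq\eps.
\end{equation}
If this holds for $H$, then it holds for every smaller member of $\N$.

By intersecting subgroups and refining partitions, we see that the $R$-structured functions form a linear space. This space is closed, contains the constants, and is preserved by $\phi\mapsto|\phi|$. Hence it equals $L^2(\Z^R)$ for some $\sigma$-algebra $\Z^R$.

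The next lemma is a form of Furstenberg's dichotomy between relative compactness and relative weak mixing~\cite[Chapter 6]{Fur}.

\begin{lemma}\label{lem:dich}
If $|f|\leq1$ and $\sfE(f\,|\,\Z^R)=0$, then $[f;R,H,\K_H]=0$ for every $H\in\N$.
\end{lemma}

\begin{proof}
Let $(x,x')$ have law $\mu\times_{\K_H}\mu$. Let $\Psi$ be the projection of $f\otimes f$ onto the $(R\times R)^H$-invariant functions, and put
\[
\phi(x):=\sfE\big(\Psi(x,x')f(x')\,\big|\,x\big).
\]
Then $\langle f,\phi\rangle=\|\Psi\|_2^2=[f;R,H,\K_H]$. So it suffices to show that $\phi$ is $R$-structured.

For $h\in H$, the invariance of $\Psi$ and of the joining gives
\[
\phi(R^hx)=\sfE\big(\Psi(x,x')f(R^hx')\,\big|\,x\big).
\]
Approximate $\Psi$ to within $\eps/2$ in $L^2$ by a finite sum $\sum_i\alpha_i\otimes\beta_i$ of products of bounded functions. Then, for every $h\in H$, the function $\phi R^h$ is within $\eps/2$ of
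\[
\sum_i\alpha_i\,\sfE(\beta_i\cdot fR^h\,|\,\K_H).
\]
The coefficients of the $\alpha_i$ are $\K_H$-measurable and bounded uniformly in $h$. Rounding them to a sufficiently fine finite grid gives~(\ref{eq:struct}).
\end{proof}

\subsection{A lower bound for the structured parts}

Now put
\[
f:=1_A,\qquad F:=\sfE(f\,|\,\Z^S),\qquad F':=\sfE(f\,|\,\Z^T).
\]
Both $F$ and $F'$ take values in $[0,1]$ and are positive almost everywhere on $A$. Hence
\[
\kappa:=\int fFF'\dd\mu>0.
\]
It is important that the constant in the next proposition does not depend on $H$.

\begin{proposition}\label{prop:lower}
There are $H_0\in\N$ and $c_0>0$ such that $\Lambda_H(f,F,F')\geq c_0$ for every $H\in\N$ contained in $H_0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Choose $\eps>0$ so that $2(16\eps/\kappa)^2\leq\kappa/4$. There are $H_0\in\N$, functions $\phi_j,\phi_j'$ for $j\leq r$, and $\K_{H_0}$-measurable partitions $(B_{a,j})_{j\leq r}$ for $a\in H_0$, such that~(\ref{eq:struct}) holds both for $(F,S,\phi_j)$ and for $(F',T,\phi_j')$. A common partition is obtained by refinement.

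Write $\K:=\K_{H_0}$ and $\|\xi\|_x:=\sfE(\xi^2\,|\,\K)(x)^{1/2}$. Let
\[
B:=\{\sfE(fFF'\,|\,\K)\geq\kappa/2\},
\]
so that $\mu(B)\geq\kappa/2$. Let $E_{a,j}$ be the set of $x\in B_{a,j}$ such that
\[
S^ax\in B,\qquad\|FS^a-\phi_j\|_x\leq\kappa/16,\qquad\|F'T^a-\phi'_j\|_x\leq\kappa/16.
\]
By Chebyshev's inequality and the choice of $\eps$,
\begin{equation}\label{eq:cover}
\sum_{j\leq r}\mu(E_{a,j})\geq\kappa/4\qquad\text{for every }a\in H_0.
\end{equation}

\emph{Step 2.} Define
\[
\Theta_g:=\sfE(f\cdot FS^g\cdot F'T^g\,|\,\K)\geq0.
\]
Let $a,b\in H_0$ and $g:=ba^{-1}$. For almost every $x\in E_{a,j}\cap E_{b,j}$ we have
\begin{align*}
\|FS^g-F\|_{S^ax}&=\|FS^b-FS^a\|_x\leq\kappa/8,\\
\|F'T^g-F'\|_{T^ax}&=\|F'T^b-F'T^a\|_x\leq\kappa/8.
\end{align*}
A $\K$-measurable function takes the same value at $S^ax$ and at $T^ax$ almost surely. So both estimates hold at the point $S^ax$, which lies in $B$. Since all the functions involved take values in $[0,1]$,
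\[
\Theta_g(S^ax)\geq\kappa/2-\kappa/8-\kappa/8=\kappa/4.
\]
Integrating over $x$, we obtain
\[
\int\Theta_{ba^{-1}}\dd\mu\geq\frac\kappa4\sum_{j\leq r}\mu(E_{a,j}\cap E_{b,j}).
\]

\emph{Step 3.} Let $H\in\N$ with $H\leq H_0$, and let $(\Phi_n)$ be a left F\o lner sequence in $H$. By the Cauchy--Schwarz inequality and~(\ref{eq:cover}),
\[
\Av_{a,b\in\Phi_n}\int\Theta_{ba^{-1}}\dd\mu\geq\frac\kappa4\sum_{j\leq r}\int\Big(\Av_{a\in\Phi_n}1_{E_{a,j}}\Big)^2\dd\mu\geq\frac{\kappa^3}{64r}=:c_0.
\]
So there is $a_n\in\Phi_n$ such that the average of $\int\Theta_g\dd\mu$ over $g\in\Phi_na_n^{-1}$ is at least $c_0$. These sets also form a left F\o lner sequence in $H$. By Theorem A the averages over them converge to $\Lambda_H(f,F,F')$.
\end{proof}

\subsection{Completed proof of Theorem D}

\begin{proof}[Proof of Theorem D]
For every $H\in\N$,
\[
\Lambda_H(f,f,f)=\Lambda_H(f,F,F')+\Lambda_H(f,f-F,f)+\Lambda_H(f,F,f-F').
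\]
Lemma~\ref{lem:dich} gives
\[
[f-F;S,H,\K_H]=[f-F';T,H,\K_H]=0.
\]
So, by Proposition~\ref{prop:control}, the last two terms have absolute value at most $e_H(f,T)^{1/4}$ and $e_H(F,S)^{1/4}$ respectively.

The functions $f$ and $F$ do not depend on $H$, so both bounds tend to $0$ along $\N$. Choose $H\leq H_0$ for which their sum is less than $c_0/2$. Proposition~\ref{prop:lower} then gives $\Lambda_H(f,f,f)\geq c_0/2$. By~(\ref{eq:index}),
\[
c=\Lambda_G(f,f,f)>0.
\]

Finally, let $Y$ be the set of $g$ for which $\mu(A\cap(S^g)^{-1}A\cap(T^g)^{-1}A)>c/2$. If $Y$ is not syndetic, then for each $n$ we may choose $g_n\notin F_n^{-1}Y$. The sets $F_ng_n$ form a left F\o lner sequence and are disjoint from $Y$. The averages along this sequence are at most $c/2$, whereas by Theorem A they converge to $c$. This contradiction shows that $Y$ is syndetic.
\end{proof}

\begin{thebibliography}{99}

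\bibitem{Aus} Austin, T.: Ajtai--Szemer\'edi theorems over quasirandom groups. In: Recent Trends in Combinatorics, IMA Vol. Math. Appl. 159. Springer (2016)

\bibitem{Aus2} Austin, T.: Non-conventional ergodic averages for several commuting actions of an amenable group. J. Anal. Math. \textbf{130} (2016)

\bibitem{Aus3} Austin, T.: A proof of Walsh's convergence theorem using couplings. Int. Math. Res. Not. (2015)

\bibitem{BL} Bergelson, V., Leibman, A.: Failure of the Roth theorem for solvable groups of exponential growth. Ergodic Theory Dynam. Systems \textbf{24}, 45--53 (2004)

\bibitem{BMZ} Bergelson, V., McCutcheon, R., Zhang, Q.: A Roth theorem for amenable groups. Amer. J. Math. \textbf{119}, 1173--1211 (1997)

\bibitem{BHR} Bhangale, A., Harsha, P., Roy, S.: Mixing of 3-term progressions in quasirandom groups. In: ITCS 2022, LIPIcs \textbf{215}, 20:1--20:9 (2022)

\bibitem{CL} Conze, J.-P., Lesigne, E.: Th\'eor\`emes ergodiques pour des mesures diagonales. Bull. Soc. Math. France \textbf{112}, 143--175 (1984)

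\bibitem{Fur} Furstenberg, H.: Recurrence in Ergodic Theory and Combinatorial Number Theory. Princeton University Press (1981)

\bibitem{FK} Furstenberg, H., Katznelson, Y.: An ergodic Szemer\'edi theorem for commuting transformations. J. Anal. Math. \textbf{34}, 275--291 (1978)

\bibitem{Lei} Leibman, A.: Multiple recurrence theorem for measure preserving actions of a nilpotent group. Geom. Funct. Anal. \textbf{8}, 853--931 (1998)

\bibitem{Pel} Peluse, S.: Mixing for three-term progressions in finite simple groups. Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018)

\bibitem{Tak} Takesaki, M.: Theory of Operator Algebras I. Springer (1979)

\bibitem{Tao} Tao, T.: Norm convergence of multiple ergodic averages for commuting transformations. Ergodic Theory Dynam. Systems \textbf{28}, 657--688 (2008)

\bibitem{Tao2} Tao, T.: Mixing for progressions in nonabelian groups. Forum Math. Sigma \textbf{1} (2013)

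\bibitem{Tits} Tits, J.: Free subgroups in linear groups. J. Algebra \textbf{20}, 250--270 (1972)

\bibitem{Wal} Walsh, M.N.: Norm convergence of nilpotent ergodic averages. Ann. of Math. \textbf{175}, 1667--1688 (2012)

\bibitem{Weh} Wehrfritz, B.A.F.: Infinite Linear Groups. Springer (1973)

\bibitem{ZK} Zorin-Kranich, P.: Norm convergence of multiple ergodic averages on amenable groups. J. Anal. Math. \textbf{130} (2016)

\bibitem{ZK2} Zorin-Kranich, P.: A nilpotent IP polynomial multiple recurrence theorem. J. Anal. Math. \textbf{123}, 183--225 (2014)

\end{thebibliography}

\end{document}
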